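\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pro}{\mathbb{P}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ep}{\epsilon}

\begin{document}
\title[Extremal statistics and aging for the Anderson model]{Extremal statistics and aging for the Anderson model with white noise potential in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson Hamiltonian and the parabolic Anderson model with white noise potential in dimensions two and three. We prove that the largest eigenvalues in a large box, suitably centered and scaled, converge to a Poisson point process. The eigenfunctions are exponentially localized and take the shape of the ground state of the cubic Schr\"odinger equation. This establishes the picture conjectured by Hsu and Labb\'e, with the centering defined as a quantile. We then prove that the solution of the parabolic problem concentrates on a single island, that its total mass converges after a non-linear normalization, and that it ages, with an explicit two-time correlation function.
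\end{abstract}
\maketitle

\section{Introduction and Main Results}

Heat flow in a random potential is the standard example of intermittency. At large times the solution of the parabolic Anderson model $\partial_tu=\Delta u+\xi u$ is expected to be carried by one small and remote island, on which the operator $\Delta+\xi$ has an exceptionally large local eigenvalue. From time to time a better island takes over. The waiting time for such a change should be proportional to the age of the system, which is a form of aging.

On the lattice, with an i.i.d. potential, this picture has been proved for Pareto tails \cite{klms}, \cite{mos}, for Weibull tails \cite{st}, \cite{fm} and for doubly exponential tails \cite{bks}. It rests on the extreme value theory of the eigenvalues, see \cite{bk}. That theory has been extended to a class of correlated Gaussian potentials on the lattice in \cite{clz}.

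In the continuum the canonical potential is white noise. In dimension one, McKean \cite{mck} found the Gumbel law for the principal eigenvalue, and Dumaz and Labb\'e \cite{dl} obtained Poisson statistics and the shape of the eigenfunctions. In dimensions two and three the model must be renormalized, and it was constructed in \cite{hl}, \cite{ac}, \cite{lab}, \cite{guz}, \cite{mz}. The leading order of the largest eigenvalues was determined by Chouk and van Zuijlen \cite{cz} for $d=2$ and by Hsu and Labb\'e \cite{hsl} for $d\leq3$. K\"onig, Perkowski and van Zuijlen \cite{kpz} found the leading order of the logarithm of the total mass for $d=2$. Hsu and Labb\'e conjectured that Poisson statistics and a deterministic shape hold for $d=2,3$ as well. To our knowledge these conjectures have remained open, and so have localization in one island and aging. Leading order estimates cannot tell the best island from the second best.

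We answer these questions here. Our argument resembles the route to aging that Ben Arous and G\"un \cite{bg} found for mean-field spin glasses on sub-exponential time scales. They replace a Gaussian landscape with extended valleys by independent blocks, and show that the overshoot of a block above a high level is exponential. They then show that a sum of exponentials over the landscape is carried by its largest term. Raised to a vanishing power, the sum converges to an extremal process, and aging is read from this limit. In our setting the valleys are the islands and the sum is the total mass.

Below we define the model and state the aging result. We then state the limit theorems behind it, discuss them, and describe the proofs.

\subsection{The Model}
Let $d\in\{1,2,3\}$, let $\xi$ be white noise on $\R^d$, and let $\Lambda_L=(-L/2,L/2)^d$. We include $d=1$ because the proofs cover it. Let $\xi_\ep$ be the convolution of $\xi$ with a smooth, even, compactly supported mollifier at scale $\ep$. For a bounded open set $O$, the Anderson Hamiltonian $H_O$ is the limit of $\Delta+\xi_\ep-c_\ep$ with Dirichlet boundary conditions, where $c_\ep$ are the renormalization constants. The construction is recalled in Section \ref{secblock}. We denote its eigenvalues by $\lambda_1(O)\geq\lambda_2(O)\geq\cdots$.

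Fix a continuous, compactly supported $u_0\geq0$ that is not identically zero. We define the solution of the parabolic Anderson model as the increasing limit
\[
u(t)=\lim_{R\to\infty}u_R(t),\qquad u_R(t)=e^{tH_{\Lambda_R}}u_0 .
\]
Its total mass $U(t)=\int u(t,x)dx$ is a.s. finite (see the proof of Lemma \ref{exit}). We set $p(t)=u(t)/U(t)$. The \emph{center} of a probability density on $\R^d$ is the vector of the smallest medians of its coordinates. Let $X(t)$ be the center of $p(t)$.

Let $Q$ be the unique positive radial solution in $H^1(\R^d)$ of $\Delta Q+Q^3=Q$, and put
\[
\gamma=2-\frac d2,\qquad \rho=\frac12\int Q^4,\qquad \bar a_L=\Big(\frac{d\log L}{\rho}\Big)^{1/\gamma}.
\]

\subsection{Localization in one island and aging}

\begin{theorem}\label{aging}(Aging for the parabolic Anderson model)

(i) As $t\to\infty$, in probability,
\[
\int_{\R^d}\Big|p(t,x)-\frac{\bar a_t^{d/2}}{\|Q\|_1}\,Q\big(\sqrt{\bar a_t}\,(x-X(t))\big)\Big|dx\longrightarrow0 .
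\]

(ii) For all $\theta>0$ and $\ep\in(0,2)$,
\begin{multline}\label{corr}
\lim_{t\to\infty}\pro\big[\|p((1+\theta)t)-p(t)\|_1\leq\ep\big]\\
=\int_{\R^d}\Big(\int_{\R^d}\max\big\{e^{|z|-|y|},e^{(|z|-|y|)/(1+\theta)}\big\}dy\Big)^{-1}dz .
\end{multline}
\end{theorem}

\begin{remark}
The right-hand side of (\ref{corr}) decreases from $1$ to $0$ as $\theta$ goes from $0$ to $\infty$. It comes from the same limiting competition between islands as on the lattice \cite{st}, \cite{bks}, with the Euclidean norm in place of the $\ell^1$ norm.
\end{remark}

\subsection{Poisson and extremal processes as limits for the spectrum and the total mass}
Let $\Pi$ be a Poisson point process on $\R^d\times\R$ with intensity $dz\,e^{-\eta}d\eta$.

\begin{theorem}\label{spec}(The top of the spectrum)

There are deterministic numbers $a_L\sim\bar a_L$ such that the following holds with $b_L=a_L^{1-\gamma}/(\gamma\rho)$. Fix $A>0$. Let $\lambda_k=\lambda_k(\Lambda_{AL})$, let $\varphi_k$ be corresponding orthonormal eigenfunctions, and let $x_k$ be the center of $\varphi_k^2$. Let $L\to\infty$.

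(i) For every $n$, the vector $\big(x_k/L,(\lambda_k-a_L)/b_L\big)_{k\leq n}$ converges in law to the $n$ highest points of $\Pi$ in $\Lambda_A\times\R$.

(ii) For every $k$, with a suitable choice of the sign of $\varphi_k$, in probability,
\[
a_L^{-d/4}\varphi_k\Big(x_k+\frac{\cdot}{\sqrt{a_L}}\Big)\longrightarrow\frac{Q}{\|Q\|_2},\qquad
\frac1{a_L}\,\xi\Big(x_k+\frac{\cdot}{\sqrt{a_L}}\Big)\longrightarrow Q^2 .
\]
The first limit holds in $L^1\cap L^\infty(\R^d)$, the second against every test function.

(iii) There are constants $c,C>0$ such that for every $k$, with probability tending to one, $\int e^{c\sqrt{a_L}|x-x_k|}\varphi_k(x)^2dx\leq C$.
\end{theorem}

\begin{remark}
In particular $(\lambda_1(\Lambda_L)-a_L)/b_L$ converges to the Gumbel law, so $a_L$ can be taken to be the $1/e$-quantile of $\lambda_1(\Lambda_L)$. We identify only the leading order of $a_L$. We do not obtain an explicit expansion of it up to $o(b_L)$.
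\end{remark}

For the parabolic problem the relevant length at time $t$ is
\[
L(t)=t\,\bar a_t^{1/2-\gamma}/(\gamma\rho).
\]
It is chosen so that $L\sqrt{a_L}\sim tb_L$ for $L=L(t)$. For $s>0$ define
\[
Y(s)=\max\{\eta:(z,\eta)\in\Pi,\ z\in\Lambda_{s^{1/d}}\},\qquad \Psi(s)=\max_{(z,\eta)\in\Pi}(s\eta-|z|).
\]
The second maximum is a.s. attained at a single point, whose position we call $Z(s)$. The process $Y$ is the extremal process generated by the Gumbel law.

\begin{theorem}\label{mass}(Convergence of the principal eigenvalue and of the total mass)

In the sense of finite dimensional distributions in $s>0$,

(i) $\big(\lambda_1(\Lambda_{s^{1/d}L})-a_L\big)/b_L\longrightarrow Y(s)$ as $L\to\infty$;

(ii) with $L=L(t)$, as $t\to\infty$,
\[
\bigg(\frac{X(st)}{L},\ \Big(\frac{U(st)}{e^{sta_L}}\Big)^{1/(tb_L)}\bigg)\longrightarrow\big(Z(s),e^{\Psi(s)}\big).
\]
\end{theorem}

\subsection{Discussion of the results}
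An island has radius of order $a_L^{-1/2}$. An island at $x$ with eigenvalue $\lambda$ contributes about $\exp(t\lambda-\sqrt{a_L}|x|)$ to the mass. The gain from a better eigenvalue balances the cost of the journey at distance $L(t)$. For $d=2$ the top eigenvalues have spacings of order one, and $L(t)$ is of order $t/\sqrt{\log t}$. For $d=3$ the spacings are of order $\log L$ and $L(t)=2t/\rho$, so the motion of the mass is ballistic. In both cases the limit of $X(t)/L(t)$ has density proportional to $e^{-|z|}$.

The contributions of the two best islands differ by a factor that is exponential in $tb_L$. For this reason $U(t)$ has no non-degenerate limit under a linear normalization. The power $1/(tb_L)$ plays the role of the vanishing index in \cite{bg}.

\subsection{The Outline of the proofs}
We cut space into blocks of polylogarithmic size, whose principal eigenvalues are i.i.d. In \cite{bg} the overshoot in one block is computed explicitly from the covariance. No such computation is available here. We use instead that the principal eigenvalue is a convex function of the noise, a property that renormalization does not affect. By Ehrhard's inequality its distribution function is then concave on the Gaussian scale. This allows us to differentiate the logarithmic tail asymptotics, which gives the exponential overshoot. The use of Ehrhard's inequality for the regularity of laws of Gaussian suprema is classical, see \cite{lif}. To describe the inside of a block, we use Gaussian isoperimetry to write the noise as a typical sample plus a function in $L^2$.

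Since white noise is independent on disjoint blocks, the Gaussian comparison and re-sampling of \cite{bg} are replaced by a comparison of quadratic forms. Finally, to show that one term carries the mass, we need the exact rate of decay of the eigenfunctions. The upper bound uses Agmon's weights \cite{agm}, and the lower bound uses Moser's logarithmic test function \cite{mo}.

Section \ref{secblock} treats the independent blocks and Section \ref{seccomp} compares them with the full operator. Section \ref{secdecay} contains the decay estimates, and Section \ref{secproofs} proves the three theorems. Throughout, $\|\cdot\|$ is the $L^2$ norm, and w.h.p. means with probability tending to one as $L\to\infty$. For random quantities, limits and $o(\cdot)$ are understood in probability.

\section{Extremal statistics of the independent blocks}\label{secblock}

\subsection{The quadratic form}
We need one result from the theory of singular equations. For $d=2$ it goes back to \cite{hl}. For $d=3$ see \cite{guz} on the torus and \cite{mz} on $\R^d$. For $d=1$ one takes $W_n=0$ and $c_\ep=0$.

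\begin{theorem}\label{input}(Exponential transform, \cite{hl}, \cite{guz}, \cite{mz})
There are constants $c_\ep$, a number $\kappa>0$ and a deterministic sequence $\ep_n\to0$ with the following property. Almost surely, for every cube $B$ there are smooth functions $W_n$ such that, on a neighborhood of $\bar B$, $W_n$ converges uniformly and
\[
e^{2W_n}\big(\xi_{\ep_n}-c_{\ep_n}+\Delta W_n+|\nabla W_n|^2\big)
\]
converges in the H\"older--Besov space $C^{-1+\kappa}$.
\end{theorem}

By cutting off and applying $(1-\Delta)^{-1}$, we can write the displayed function on $B$ as $g_n-\operatorname{div}f_n$, where $f_n$ and $g_n$ converge uniformly. Let $W,f,g$ be the limits. For open $O\subset B$ set $\D(O)=e^WH_0^1(O)$ and
\begin{equation}\label{form}
\q(e^Wv,e^Wv')=\int\big(-e^{2W}\nabla v\cdot\nabla v'+f\cdot\nabla(vv')+gvv'\big),\qquad \q(u)=\q(u,u).
\end{equation}
Integration by parts shows that the same formula with $W_n,f_n,g_n$ is the form of $\Delta+\xi_{\ep_n}-c_{\ep_n}$. As forms in $v\in H^1_0(O)$ these converge in norm. Their negatives are uniformly coercive after adding a large multiple of $\|e^{W_n}v\|^2$. By the Lax--Milgram lemma the resolvents converge in norm to that of the operator $H_O$ associated with $\q$, which has compact resolvent. In particular $\D(O)$ and $\q$ do not depend on the choice of $B$ or $W_n$. We record some consequences.

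The semigroup $e^{tH_O}$ preserves positivity and increases with $O$, because the approximating semigroups do. Since $\q(|u|)=\q(u)$, the principal eigenfunction can be taken non-negative. Since $\lambda_1(O)=\sup_{O'\Subset O}\lambda_1(O')$, this eigenvalue depends only on the noise in $O$.

As $d\leq3$, we have $\|v\|_4^2\leq\delta\|\nabla v\|^2+C_\delta\|v\|^2$ for every $\delta>0$. So the above argument only needs $g_n\to g$ in $L^2$. Hence, if a distribution satisfies the conclusion of Theorem \ref{input} on $B$, then adding any $h\in L^2$ to it adds $\int hu^2$ to $\q(u)$.

For a Lipschitz function $\omega$, (\ref{form}) gives
\begin{equation}\label{ims}
\q(u,\omega^2u)=\q(\omega u)+\|u\nabla\omega\|^2 .
\end{equation}
Summing over a family with $\sum\omega_i^2=1$ yields the IMS localization formula
\begin{equation}\label{ims2}
\q(u)=\sum_i\q(\omega_iu)+\sum_i\|u\nabla\omega_i\|^2 .
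\end{equation}
For $r\geq1$ and $z\in\Z^d$ let $\chi_z^r(x)=\prod_i\cos(\frac\pi2(x_i/r-z_i))$ on $rz+\Lambda_{2r}$, and $\chi^r_z=0$ elsewhere. Then $\sum_z(\chi_z^r)^2=1$, so
\begin{equation}\label{cubes}
\q(u)\leq\sum_z\lambda_1(rz+\Lambda_{2r})\|\chi^r_zu\|^2+Cr^{-2}\|u\|^2 .
\end{equation}

\subsection{One block}
From now on
\[
r=\lceil\log L\rceil,\qquad \ell=2r^2,\qquad C_z=rz+\Lambda_{2r},\qquad D_j=\ell j+\Lambda_\ell\qquad(z,j\in\Z^d).
\]
We call the $D_j$ \emph{blocks}. The variables $\mu_j=\lambda_1(D_j)$ are i.i.d. The first proposition describes their tail.

\begin{proposition}\label{tail}
There is $a=a_L\sim\bar a_L$ such that the following holds with $b=b_L=a^{1-\gamma}/(\gamma\rho)$.

(i) For all $s\in\R$, $(L/\ell)^d\,\pro(\mu_0>a+sb)\to e^{-s}$.

(ii) For every $K>0$ there are $C,c>0$ such that, for large $L$ and all $s\geq-K$,
\[
\pro(\lambda_1(C_0)>a+sb)\leq C(r/L)^de^{-cs}+L^{-3d}.
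\]
\end{proposition}

Note that $r^{-2}=o(b)$ and $b=o(a)$. By (i) and independence, on $\Lambda_A\times(-K,\infty]$ for all $A$ and $K$,
\begin{equation}\label{ppp}
\sum_j\delta_{(\ell j/L,\,(\mu_j-a)/b)}\longrightarrow\Pi\quad\text{in law.}
\end{equation}

The second proposition describes an island. Put
\[
\psi_y=a^{d/4}Q(\sqrt a(\cdot-y))/\|Q\|,\qquad \xi^y=a^{-1}\xi(y+\cdot/\sqrt a).
\]
We call an open set \emph{small} if it is contained in $\Lambda_{L\log L}$ and has diameter at most $\ell^3$.

\begin{proposition}\label{shape}
(i) For every $\ep>0$ there is $\delta>0$ such that the following holds w.h.p. Whenever $O$ is small, $u\in\D(O)$, $\|u\|=1$ and $\q(u)\geq(1-\delta)a$, there are $y\in\R^d$ and a sign such that $\|u\mp\psi_y\|\leq\ep$ and
\[
|\langle\xi^y-Q^2,\zeta\rangle|\leq\ep\|\zeta\|+o(1)\quad\text{for each fixed }\zeta\in C_c^\infty(\R^d).
\]

(ii) There is $\delta_0>0$ such that w.h.p. $\lambda_2(O)\leq(1-\delta_0)a$ for all small $O$.
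\end{proposition}

The proofs use the following classical results. Here $\Phi$ is the standard normal distribution function.

\begin{theorem}\label{classical}
(a) (Borell \cite{bor}) Let a compact set $\mathcal K$ have measure at least $1/2$ for a centered Gaussian measure on a separable Banach space. Then $\mathcal K$ plus the Cameron--Martin ball of radius $t$ has measure at least $\Phi(t)$.

(b) (Ehrhard \cite{ehr}) If $G$ is the a.s. finite supremum of countably many jointly Gaussian variables, not necessarily centered, then $x\mapsto\Phi^{-1}(\pro(G\leq x))$ is concave.

(c) (Lions \cite{lio}, Kwong \cite{kwo}) For $v\in H^1(\R^d)$ and $E>0$,
\begin{equation}\label{sob}
\|\nabla v\|^2+E\|v\|^2\geq\sqrt{2\rho}\,E^{\gamma/2}\|v\|_4^2 .
\end{equation}
For $E=1$, every optimizing sequence with $\|v_n\|_4=1$ converges in $H^1$ to $Q/\|Q\|_4$ after translations and changes of sign.
\end{theorem}

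Let $I_z=z+\Lambda_2$ and $B_z=z+\Lambda_6$ for $z\in\Z^d$. The next lemma turns the qualitative Theorem \ref{input} into a quantitative statement.

\begin{lemma}\label{decomp}
For every $\delta>0$ there are a constant $M$ and random variables $T_z$ with $\pro(T_z>t)\leq e^{-t^2/2}$ such that a.s. the following holds for each $z$. On $B_z$ we have $\xi=\xi'+h$ with $\|h\|\leq T_z$ and $\|\xi'\|_{C^{-7/4}(B_z)}\leq M$. Moreover, $\q$ is given on $\D(B_z)$ by (\ref{form}) with coefficients $W$, $f$ and $g+e^{2W}h$, where
\[
\|W\|_\infty\leq\delta,\qquad\|f\|_\infty\leq\delta,\qquad\|g\|_\infty\leq M .
\]
\end{lemma}

\begin{proof}
By stationarity we take $z=0$. In (\ref{form}) choose a smooth $W'$ with $\|W-W'\|_\infty\leq\delta$, and substitute $v=e^{-W'}v_1$. This gives a formula of the same type with $W-W'$ in place of $W$ and with new continuous $f,g$. Next subtract a smooth approximation from $f$, and move it into $g$ by integrating by parts. Thus a.s. the form has a representation with $\|W\|_\infty,\|f\|_\infty\leq\delta$ and $g$ bounded. Also $\xi\in C^{-7/4}_{\rm loc}$ a.s., since $d\leq3$.

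Consider the distributions in $H^{-2}(\Lambda_7)$ that satisfy the conclusion of Theorem \ref{input} on $B_0$, have norm at most $M$ in $C^{-7/4}(B_0)$, and admit such a representation with $\|g\|_\infty\leq M$. They form an analytic set, which is therefore measurable. For large $M$ it contains a compact set $\mathcal K$ of probability at least $1/2$. Let $T_0=\min\{\|h\|:\xi-h\in\mathcal K\}$. The tail bound follows from Theorem \ref{classical}(a), and the formula for $\q$ from the rule for adding $h\in L^2$.
\end{proof}

Let $\delta$ be small. Suppose that $u=e^Wv\in\D(B_z)$ satisfies $\q(u)\geq E\|u\|^2$, with $E$ large in terms of $\delta$. Since $|\int f\cdot\nabla v^2|\leq\delta(\|\nabla v\|^2+\|v\|^2)$, we get, with an absolute constant $C$,
\begin{equation}\label{basic}
(1-C\delta)\big(\|\nabla v\|^2+E\|v\|^2\big)\leq\int e^{2W}hv^2\leq e^{2\delta}T_z\|v\|_4^2 .
\end{equation}
We now recover the logarithmic tail estimate of \cite{cz}, \cite{hsl} in our normalization.

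\begin{lemma}\label{logtail}
As $E\to\infty$, $\log\pro(\lambda_1(I_0)>E)\sim-\rho E^\gamma$.
\end{lemma}

\begin{proof}
By (\ref{basic}) and (\ref{sob}), $\lambda_1(B_0)>E$ implies $T_0\geq(1-C\delta)\sqrt{2\rho}E^{\gamma/2}$. This gives the upper bound.

For the lower bound let $h$ be the restriction of $EQ^2(\sqrt E\,\cdot)$ to $\Lambda_7$, so that $\|h\|^2\leq2\rho E^\gamma$. Since $\pro(\langle\xi,h\rangle>\|h\|)<1/4$, the Cameron--Martin formula gives
\[
\pro(\xi\in\mathcal K+h)\geq\tfrac14\exp(-\|h\|-\|h\|^2/2).
\]
On this event, test $\q$ with $e^Wv$, where $v$ is $Q(\sqrt E\,\cdot)$ times a fixed cutoff supported in $I_0$. As $\int(Q^4-|\nabla Q|^2)=\int Q^2$, we find $\lambda_1(I_0)\geq(1-C\delta)E$ for large $E$. Finally let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tail}]
By monotonicity and (\ref{cubes}) at scale one, $\lambda_1(I_0)\leq\mu_0\leq\max_z\lambda_1(I_z)+C$, where the maximum is over $O(\ell^d)$ cubes. Hence Lemma \ref{logtail} gives
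\begin{equation}\label{rough}
\pro(\mu_0>x\bar a_L)=L^{-dx^\gamma+o(1)}\quad\text{for every }x>0 .
\end{equation}
The principal eigenvalue of $\Delta+\xi_{\ep_n}-c_{\ep_n}$ in $D_0$ is the supremum of countably many affine functionals of $\xi$. By Theorem \ref{classical}(b) and passage to the limit in $n$, the function $G_L(E)=\Phi^{-1}(\pro(\mu_0\leq E))$ is concave. By (\ref{rough}),
\[
G_L(x\bar a_L)/\sqrt{2d\log L}\longrightarrow x^{\gamma/2},\qquad x>0 .
\]
When concave functions converge pointwise to a $C^1$ function, their one-sided derivatives converge locally uniformly. Also $\Phi'(G)/(1-\Phi(G))\sim G$ as $G\to\infty$. Therefore, uniformly for almost every $E$ with $E/\bar a_L$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{hazard}
-\frac{d}{dE}\log\pro(\mu_0>E)\sim G_L(E)G_L'(E)\sim\gamma\rho E^{\gamma-1}.
\end{equation}
In this range $G_L$ is locally Lipschitz. So we can define $a$ by $\pro(\mu_0>a)=(\ell/L)^d$, and $a\sim\bar a_L$ by (\ref{rough}). Integrating (\ref{hazard}) from $a$ to $a+sb$ proves (i).

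If $s\geq-K$ and $a+sb\leq16\bar a_L$, the same integration gives $\pro(\mu_0>a+sb)\leq C(\ell/L)^de^{-cs}$. The block $D_0$ contains $r^d$ disjoint translates of $C_0$. Hence $\pro(\lambda_1(C_0)>E)\leq2r^{-d}\pro(\mu_0>E)$ whenever the last probability is at most $1/2$. This proves (ii) in that range. Above $16\bar a_L$ we use (\ref{rough}) and $16^\gamma\geq4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shape}]
Fix a small $\delta$. By Lemma \ref{decomp} and a union bound, w.h.p.
\begin{equation}\label{Tbound}
T_z\leq(1+\delta)\sqrt{2\rho}\,a^{\gamma/2}\quad\text{for all }z\in\Z^d\cap\Lambda_{2L\log L}.
\end{equation}
By (\ref{basic}) and (\ref{sob}), it follows that $\lambda_1(B_z)\leq(1+C\delta)a$ for these $z$. Call $I_z$ \emph{high} if $\lambda_1(I_z)>0.9a$. Two given disjoint cubes are both high with probability $L^{-2d(0.9)^\gamma+o(1)}$, and $2(0.9)^\gamma>1$. So w.h.p. no small set meets two disjoint high cubes.

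Let $u$ be as in (i). By (\ref{cubes}) at scale one, the sum of $\|\chi_z^1u\|^2$ over the cubes that are not high is at most $C\delta$. The high cubes that meet $O$ intersect each other, so they lie in some $z+\Lambda_4$. Take $\omega^2+\tilde\omega^2=1$, with bounded gradients, such that $\omega=1$ on $z+\Lambda_4$ and $\omega=0$ outside $B_z$. Then $\|\tilde\omega u\|^2\leq C\delta$ and $\q(\tilde\omega u)\leq C\delta a$. By (\ref{ims2}), $\q(\omega u)\geq(1-C\delta)a$.

Write $\omega u=e^Wv$ on $B_z$, and rescale by setting
\[
\tilde v=a^{-d/4}v(\cdot/\sqrt a),\qquad V=a^{-1}(e^{2W}h\mathbf 1_{B_z})(\cdot/\sqrt a).
\]
By (\ref{basic}) and (\ref{Tbound}),
\[
(1-C\delta)\|\tilde v\|_{H^1}^2\leq\int V\tilde v^2,\qquad\|V\|\leq(1+C\delta)\sqrt{2\rho},\qquad\|\tilde v\|=1+O(\delta).
\]
So $\tilde v$ is almost optimal in (\ref{sob}), and the pair $V,\tilde v^2$ is almost optimal in the Cauchy--Schwarz inequality. By Theorem \ref{classical}(c), after a translation $\tilde v$ is close to $\pm Q/\|Q\|$ in $H^1$ and $V$ is close to $Q^2$ in $L^2$. The errors tend to zero with $\delta$.

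Since $|W|\leq\delta$, this gives the bound on $u\mp\psi_y$, and it shows that the contribution of $h$ to $\xi^y$ is within $\ep$ of $Q^2$ in $L^2$. The point $y$ is within $O(a^{-1/2})$ of $z+\Lambda_4$, so the rescaled test function is supported in $B_z$ for large $L$. The contribution of $\xi'$ to $\langle\xi^y,\zeta\rangle$ is then $O(a^{-1+7/8})$. This proves (i).

For (ii) take the $\delta$ that corresponds to $\ep=1/2$. If $\lambda_2(O)>(1-\delta)a$, then (i) applies to the whole unit circle of a two-dimensional space. The circle is then covered by the set of points within distance $1/2$ of $\{\psi_y:y\in\R^d\}$ and by the negative of this set. The two sets are closed and non-empty. They are disjoint because $\|\psi_y+\psi_{y'}\|\geq\sqrt2$. This contradicts the connectedness of the circle.
\end{proof}

\section{Comparison}\label{seccomp}

We now compare the operator in $\Lambda=\Lambda_{AL}$ with the independent blocks. List the blocks contained in $\Lambda$ as $D_{(1)},D_{(2)},\dots$, so that their principal eigenvalues satisfy $\mu_{(1)}\geq\mu_{(2)}\geq\cdots$. Let $\phi_{(i)}\geq0$ be their normalized principal eigenfunctions. The symbols $\lambda_k,\varphi_k,x_k$ are as in Theorem \ref{spec}.

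\begin{proposition}\label{compare}
For every fixed $k$, with a suitable choice of the sign of $\varphi_k$,
\[
\lambda_k=\mu_{(k)}+o(b),\qquad\|\varphi_k-\phi_{(k)}\|\to0,\qquad\|\varphi_k-\psi_{x_k}\|\to0 .
\]
\end{proposition}

This follows from an inequality between forms, which we state with weights for later use. Fix $\delta\in(0,1/4]$. Call $C_z$ \emph{bad} if it meets $\Lambda_{2L^2}$ and $\lambda_1(C_z)>\delta a$. Call a block bad if it meets a bad cube $C_z$. A \emph{weight} is a Lipschitz function $F$ with $|\nabla F|^2\leq(1-2\delta)a$ that is constant on each bad block. Put
\[
\q_F(u)=\q(u)+\|u\nabla F\|^2 .
\]
On a bad cube $\nabla F=0$ a.e. On the other cubes meeting $\Lambda_{2L^2}$ we have $\lambda_1(C_z)+|\nabla F|^2\leq(1-\delta)a$. So (\ref{cubes}) gives, for $u\in\D(\Lambda_{2L^2})$,
\begin{equation}\label{wcubes}
\q_F(u)\leq\sum_z\max\{\lambda_1(C_z),(1-\delta)a\}\|\chi^r_zu\|^2+Cr^{-2}\|u\|^2 .
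\end{equation}

\begin{lemma}\label{forms}
Fix $K>0$, let $E=a-Kb$, and let $N$ be the number of $i$ with $\mu_{(i)}>E$. W.h.p. the blocks $D_{(1)},\dots,D_{(N)}$ are bad, and there are functions $0\leq e_i\leq\phi_{(i)}$ such that, for every weight $F$ and every $u\in\D(\Lambda)$,
\begin{equation}\label{key}
\q_F(u)\leq(E+Cr^{-2})\|u\|^2+\sum_{i=1}^N(\mu_{(i)}-E)\langle u,e_i\rangle^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from (\ref{cubes}). Call $\ell j+\Lambda_{\ell-2r}$ the core of $D_j$. By Proposition \ref{tail}(ii), the expected number of cubes $C_z$ that meet $\Lambda$ and have $\lambda_1(C_z)>E$ is bounded. Only a fraction $O(r/\ell)$ of the cubes fail to lie in a core. Similarly, by Proposition \ref{tail}(i), w.h.p. no block with $\mu_j>E$ meets $\partial\Lambda$. Hence w.h.p. every $C_z$ that meets $\Lambda$ and has $\lambda_1(C_z)>E$ lies in the core of one of $D_{(1)},\dots,D_{(N)}$.

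Choose non-negative $C/r$-Lipschitz functions with $\omega_0^2+\dots+\omega_N^2=1$, such that for $i\geq1$ the function $\omega_i$ equals $1$ on the core of $D_{(i)}$ and vanishes outside $D_{(i)}$. The function $\omega_0u$ vanishes on these cores, so (\ref{wcubes}) gives
\[
\q_F(\omega_0u)\leq(E+Cr^{-2})\|\omega_0u\|^2 .
\]
For $i\geq1$, $F$ is constant on $D_{(i)}$, and $\lambda_2(D_{(i)})\leq E$ by Proposition \ref{shape}(ii). Therefore
\[
\q_F(\omega_iu)\leq E\|\omega_iu\|^2+(\mu_{(i)}-E)\langle\omega_iu,\phi_{(i)}\rangle^2 .
\]
We sum these bounds using (\ref{ims2}), and set $e_i=\omega_i\phi_{(i)}$.
\end{proof}

By (\ref{ppp}), the limiting probability of $\{N>k\}$ tends to one as $K\to\infty$. When proving a statement in probability about a fixed $k$, we may therefore assume that $N>k$. We do so from now on.

\begin{proof}[Proof of Proposition \ref{compare}]
The $\phi_{(i)}$ are supported in disjoint blocks, so $\lambda_i\geq\mu_{(i)}$. The $e_i$ are orthogonal and have norm at most one. Hence (\ref{key}) with $F=0$ and the min-max principle give $\lambda_i\leq\mu_{(i)}+Cr^{-2}$ for $i\leq N$. This proves the first claim. Together with (\ref{ppp}), it shows that each $(\lambda_i-\lambda_{i+1})/b$ converges in law to a positive finite variable.

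We prove the second claim by induction on $k$. Write $\phi_{(k)}=\sum_i\alpha_i\varphi_i$. By the induction hypothesis $\alpha_i\to0$ for $i<k$. From $\mu_{(k)}=\sum_i\alpha_i^2\lambda_i$ we get
\[
(\lambda_k-\lambda_{k+1})\sum_{i>k}\alpha_i^2\leq\lambda_k-\mu_{(k)}+\sum_{i<k}\alpha_i^2(\lambda_i-\lambda_k)=o(b).
\]
Thus $\alpha_k^2\to1$.

Finally, Proposition \ref{shape}(i) applied to $\phi_{(k)}$ shows that $\inf_y\|\varphi_k-\psi_y\|\to0$. Since $Q$ is positive and radial, $\|\varphi_k-\psi_y\|\to0$ forces $\sqrt a|x_k-y|\to0$. This proves the third claim.
\end{proof}

\section{Decay results}\label{secdecay}

This section has three estimates: an upper bound on the eigenfunctions, a matching lower bound on the solution, and a bound on the mass that leaves $\Lambda$. We first construct the weights. For $\delta\in(0,1/4]$, let $\varrho(x,y)$ be the infimum, over paths from $x$ to $y$, of the length of the path outside the closures of the bad blocks. Then $\sigma\varrho(y,\cdot)$ is a weight whenever $\sigma^2\leq(1-2\delta)a$.

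\begin{lemma}\label{metric}
W.h.p. $\varrho(x,y)\geq(1-\delta)|x-y|-\ell^2$ for all $x,y\in\R^d$.
\end{lemma}

\begin{proof}
By (\ref{rough}), a cube $C_z$ is bad with probability at most $L^{-c}$, where $c=c(\delta)>0$. Disjoint cubes are independent. A union bound over $O(L^{2d})$ positions gives a constant $n=n(\delta)$ such that w.h.p. every closed ball of radius $\ell^2$ meets the closures of at most $n$ bad blocks. Consider a path from the center of such a ball until its first exit. By projecting on the radial coordinate, its length outside the bad blocks is at least $\ell^2-n\sqrt d\,\ell\geq(1-\delta)\ell^2$. A path from $x$ to $y$ contains at least $\lfloor|x-y|/\ell^2\rfloor$ consecutive pieces of this kind.
\end{proof}

\begin{lemma}\label{upper}
For every fixed $k$ and $\ep\in(0,1)$, w.h.p.
\[
\big\|\exp\big((1-\ep)\sqrt a\,(|\cdot-x_k|-2\ell^2)\big)\varphi_k\big\|\leq L .
\]
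\end{lemma}

\begin{proof}
Let $y$ be the midpoint of $D_{(k)}$, let $F=\sqrt{(1-2\delta)a}\,\varrho(y,\cdot)$, and let $w=e^F\varphi_k$. Let $2\tau$ be the smallest gap among $\mu_{(1)},\dots,\mu_{(k+1)}$, so that $\tau/b$ has a positive limit in law. Consider the quadratic form
\[
\mathcal B(u)=\q_F(u)-\lambda_k\|u\|^2-a\|u\mathbf 1_{D_{(k)}}\|^2
\]
and the space $P$ spanned by $\phi_{(1)},\dots,\phi_{(k-1)}$. Since $F$ is constant on each of $D_{(1)},\dots,D_{(N)}$, Proposition \ref{compare} and (\ref{key}) give, w.h.p.,
\[
\mathcal B(\zeta)\geq\tau\|\zeta\|^2\ \text{ for }\zeta\in P,\qquad
\mathcal B(u)\leq-\tau\|u\|^2\ \text{ for }u\perp e_1,\dots,e_{k-1}.
\]
For the same reason, the eigenvalue equation for $\varphi_k$ gives $\mathcal B(w,\zeta)=0$ for $\zeta\in P$. By (\ref{ims}), $\q_F(w)=\lambda_k\|w\|^2$. As $F=0$ on $D_{(k)}$, it follows that $\mathcal B(w)\geq-a$.

We have $\langle\phi_{(i)},e_i\rangle>0$ unless $e_i=0$. So there is $\zeta\in P$ with $w+\zeta\perp e_1,\dots,e_{k-1}$, and then
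\[
-a+\tau\|\zeta\|^2\leq\mathcal B(w+\zeta)\leq-\tau\|w+\zeta\|^2 .
\]
Hence $\|w\|^2\leq2a/\tau$, which is at most $L^2$ w.h.p. Since $|y-x_k|=O(\ell)$, Lemma \ref{metric} with $\delta$ small finishes the proof.
\end{proof}

\begin{lemma}\label{lower}
For every fixed $k$, uniformly in $t>0$,
\[
\|u_{AL}(t)\|\geq\exp\big(t\mu_{(k)}-\sqrt a\,|x_k|-o(L\sqrt a)\big).
\]
\end{lemma}

\begin{proof}
Let $O$ be the open $\ell^2$-neighborhood of the segment $[0,x_k]$. Let $\varphi\geq0$ be its normalized principal eigenfunction and $\lambda$ its eigenvalue. W.h.p. $O\subset\Lambda$, and $O$ contains $D_{(k)}$ and the support of $u_0$. Let $i\leq k$ be the smallest index such that $D_{(i)}$ meets $O$. For $d\geq2$, (\ref{ppp}) shows that $i=k$ w.h.p. For $d=1$ it shows that w.h.p. $D_{(i)}\subset O$ and $x_i\in[0,x_k]$. In both cases $\lambda\geq\mu_{(i)}\geq\mu_{(k)}$, $\lambda\sim a$ and $|x_i|\leq|x_k|$.

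We apply (\ref{key}) to $\varphi$ with $F=0$. Since $\langle\varphi,e_j\rangle=0$ for $j<i$, we get
\[
\mu_{(i)}\leq\mu_{(i+1)}+Cr^{-2}+(\mu_{(i)}-\mu_{(i+1)})\langle\varphi,e_i\rangle^2 .
\]
Thus $\langle\varphi,\phi_{(i)}\rangle\geq\langle\varphi,e_i\rangle\to1$, and so $\|\varphi-\psi_{x_i}\|\to0$. In particular, w.h.p.
\begin{equation}\label{seed}
\varphi\geq2\ \text{ on a subset of }\{|x-x_i|\leq a^{-1/2}\}\text{ of measure at least }ca^{-d/2}.
\end{equation}
By monotonicity in the domain,
\begin{equation}\label{mono}
\|u_{AL}(t)\|\geq\langle e^{tH_O}u_0,\varphi\rangle\geq e^{t\mu_{(k)}}\langle u_0,\varphi\rangle .
\end{equation}
It remains to bound $\langle u_0,\varphi\rangle$ from below.

Fix a small $\delta>0$ and assume (\ref{Tbound}), so that $T_z=o(a)$ uniformly. On a cube $B_z\subset O$ write $\varphi=e^Ww$, with $W$ from Lemma \ref{decomp}. Let $\chi\in C_c^\infty(B_z)$ with $\|\chi\|=1$. For $\ep>0$ set $G=\nabla\log(w+\ep)$ and $\beta=w/(w+\ep)$, so that $\nabla\beta=(1-\beta)G$. Testing the eigenvalue equation with $e^W\chi^2/(w+\ep)$ gives
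\[
\int e^{2W}\big(\chi^2|G|^2-2\chi\nabla\chi\cdot G\big)+\int f\cdot\nabla(\chi^2\beta)+\int(g+e^{2W}h)\chi^2\beta=\lambda\int e^{2W}\chi^2\beta .
\]
Therefore $e^{-2\delta}\|\chi G\|^2\leq e^{2\delta}\lambda+C(\|\chi G\|+M+T_z+1)$, where $C$ depends only on $\|\chi\|_{C^1}$. It follows that, uniformly in $\ep$ and $z$,
\begin{equation}\label{cacc}
\|\chi\nabla\log(w+\ep)\|\leq(e^{2\delta}+o(1))\sqrt a .
\end{equation}

First take $\chi$ constant on $I_z$ and let $\ep\to0$. By Poincar\'e's inequality, either $w=0$ a.e. on $I_z$, or $\log w\in H^1(I_z)$ and $\|\nabla\log w\|_{L^2(I_z)}\leq C\sqrt a$. In the second case (\ref{cacc}) holds with $\ep=0$ for every $\chi$ supported in $I_z$.

Now choose $y_0$ and $\chi\in C_c^\infty(\Lambda_1)$ with $\|\chi\|=1$ and $u_0\geq c\chi^2(\cdot-y_0)$. Consider the $z$ for which $z+\bar\Lambda_1$ meets the segment $[x_i,y_0]$. Consecutive cubes $I_z$ overlap, so by (\ref{seed}) the second case holds for all of them. Define
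\[
m(y)=\int\chi^2(x-y)\log\varphi(x)\,dx .
\]
By (\ref{seed}) and Poincar\'e's inequality, $m(x_i)\geq-Ca^{1/2+d/4}$. Along the segment, $\log\varphi=\log w+W$ and (\ref{cacc}) give
\[
|\nabla m(y)|\leq\|\chi(\cdot-y)\nabla\log w\|+\delta\|\nabla\chi^2\|_1\leq(e^{2\delta}+o(1))\sqrt a .
\]
By Jensen's inequality,
\[
\langle u_0,\varphi\rangle\geq ce^{m(y_0)}\geq\exp\big(-e^{2\delta}\sqrt a\,|x_i|-o(L\sqrt a)\big).
\]
Since $\delta$ is arbitrary and $|x_i|\leq|x_k|=O(L)$, the lemma follows from (\ref{mono}).
\end{proof}

\begin{lemma}\label{exit}
Let $L=L(t)$ and $s>0$. Then
\[
\lim_{A\to\infty}\liminf_{t\to\infty}\pro\big[\|u(st)-u_{AL}(st)\|_1\leq\exp(sta-Atb/20)\big]=1 .
\]
\end{lemma}

\begin{proof}
We begin with a deterministic bound for large $R$. Let $F\geq0$ be Lipschitz, with $F\geq m$ outside $\Lambda_{R/2}$, and suppose that $\q_F(u)\leq E_R\|u\|^2$ on $\D(\Lambda_{2R})$. By (\ref{ims}),
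\[
\tfrac12\tfrac{d}{dt}\|e^Fu_{2R}(t)\|^2=\q_F(e^Fu_{2R}(t))\leq E_R\|e^Fu_{2R}(t)\|^2 .
\]
So the $L^2$ norm of $u_{2R}(t)$ outside $\Lambda_{R/2}$ is at most $e^{tE_R-m}\|e^Fu_0\|$.

Let $w=u_{2R}-u_R$, so that $0\leq w\leq u_{2R}$ and $w(0)=0$. Let $0\leq\omega\leq1$ be $1$-Lipschitz, equal to $1$ on $\Lambda_{R/2}$ and to $0$ outside $\Lambda_R$. Then $\omega^2w\in\D(\Lambda_R)$ is a test function for both equations, and
\[
\tfrac12\tfrac{d}{dt}\|\omega w\|^2=\q(\omega w)+\|w\nabla\omega\|^2\leq E_R\|\omega w\|^2+e^{2tE_R-2m}\|e^Fu_0\|^2 .
\]
The inequalities of Gronwall and Cauchy--Schwarz give
\begin{equation}\label{shell}
\|u_{2R}(t)-u_R(t)\|_1\leq(2R)^{d/2}(1+\sqrt{2t})\,e^{tE_R-m}\|e^Fu_0\| .
\end{equation}
We apply this at time $st$ with $R=2^iAL$, $i\geq0$, and sum over $i$.

For $R>L^2$ take $F=|x|$ and $m=R/4$. By Lemma \ref{logtail} and (\ref{cubes}), we can take $E_R=(\log R)^3$ outside an event of probability at most $1/R$. Since $L=t^{1+o(1)}$, w.h.p. these terms add up to at most $1$. For fixed $t$, the same bound and the Borel--Cantelli lemma show that $U(t)<\infty$ a.s.

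For $R\leq L^2$ take $\delta=1/4$ and $F=\frac12\sqrt a\,\varrho(0,\cdot)$. Then $\|e^Fu_0\|\leq e^{C\sqrt a}$, and by Lemma \ref{metric} we can take $m=\sqrt aR/12$. By (\ref{wcubes}) and Proposition \ref{tail}(ii), we can take $E_R=a+b\sqrt{R/L}$ for all these $R$, outside an event of probability at most
\[
C\sum_{i\geq0}(2^iA)^de^{-c\sqrt{2^iA}}+o(1).
\]
The sum tends to zero as $A\to\infty$. Recall that $L\sqrt a\sim tb=t^{1+o(1)}$. For $A$ large in terms of $s$ and for large $t$, the bound (\ref{shell}) is therefore at most $\exp(sta-2^iAtb/15)$. Summing over $i$ finishes the proof, because $sta-Atb/20\to\infty$.
\end{proof}

\section{Proofs of Theorems \ref{aging}, \ref{spec} and \ref{mass}}\label{secproofs}

We first prove the spectral theorem. We then show that the solution is dominated by one eigenfunction, and deduce aging last.

\subsection{Proof of Theorem \ref{spec}}
Part (i) follows from (\ref{ppp}) and Proposition \ref{compare}, since $x_k$ is within $O(\ell)$ of $D_{(k)}$.

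For part (iii), let $O$ be the open ball of radius $9\ell^2$ about $x_k$, and let $O'=O\setminus\{|x-x_k|\leq a^{-1/2}\}$. W.h.p. $O$ is small and $D_{(k)}\subset O\subset\Lambda$. So $\lambda_1(O)\sim\mu_{(k)}\sim a$, while $\lambda_2(O)\leq(1-\delta_0)a$. It follows that the principal eigenfunction of $O$ is at distance $o(1)$ from $\phi_{(k)}$, and hence from $\psi_{x_k}$. A fixed positive fraction of its $L^2$ mass therefore lies outside $O'$. Expanding functions of $\D(O')$ in the eigenfunctions of $O$, we find a constant $c_0>0$ such that w.h.p. $\lambda_1(O')\leq\lambda_k-4c_0^2a$.

Let $\omega=\exp(c_0\sqrt a\operatorname{dist}(\cdot,\R^d\setminus O'))-1$. Then $\omega\varphi_k\in\D(O')$, and (\ref{ims}) gives
\[
4c_0^2a\|\omega\varphi_k\|^2\leq\|\varphi_k\nabla\omega\|^2\leq c_0^2a\|(1+\omega)\varphi_k\|^2 .
\]
Hence $\|\omega\varphi_k\|\leq1$. For small $c$, this bounds the integral in (iii) over $\{|x-x_k|\leq4\ell^2\}$. The rest of the integral tends to zero by Lemma \ref{upper}, since $\ell^2\gg\log L$.

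We turn to part (ii). Convergence of the eigenfunction in $L^2$ is in Proposition \ref{compare}, and convergence in $L^1$ then follows from (iii). For the noise we apply Proposition \ref{shape}(i) to $\phi_{(k)}$. The point $y$ given there is within $o_\ep(1)a^{-1/2}$ of $x_k$, where $o_\ep(1)\to0$ as $\ep\to0$. The bound for $\xi^y$ is uniform over bounded translates of $\zeta$, as its proof shows. Letting $\ep\to0$ gives $\langle\xi^{x_k},\zeta\rangle\to\langle Q^2,\zeta\rangle$.

For uniform convergence, assume (\ref{Tbound}) and write $\varphi_k=e^Ww$ on $B_z$. After rescaling space by $\sqrt a$, the function $w$ solves a uniformly elliptic equation in divergence form. Its first order coefficients are bounded. Its zero order coefficient is the rescaling of $(g+e^{2W}(h-\lambda_k))/a$, which is bounded in $L^2$ on unit balls. Since $2>d/2$, the De Giorgi--Nash--Moser estimates apply \cite{sta}. They bound the supremum of a solution, up to a Dirichlet boundary, and its interior H\"older norm by its local $L^2$ norm. For large $L$ the constants do not depend on $L$ or $\delta$. Far from $x_k$ the rescaled $\varphi_k$ is therefore uniformly small. Near $x_k$ it is within $C\delta$ of a function with bounded H\"older norm. Since $\delta$ is arbitrary, convergence in $L^2$ implies uniform convergence. \qed

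\subsection{Proof of Theorem \ref{mass}}
Part (i) follows from (\ref{ppp}) and Proposition \ref{compare} with $k=1$, applied to finitely many values of $A$.

For part (ii) let $L=L(t)$ and fix $s>0$. For large $A$ and $n$, put $c_k=\langle u_0,\varphi_k\rangle$ and
\[
\Psi_k=s\,\frac{\lambda_k-a}{b}-\frac{|x_k|}{L},\qquad k\leq n .
\]
Let $k_*=k_*(s)$ be the index that maximizes $\Psi_k$. Recall that $L\sqrt a\sim tb=t^{1+o(1)}$, so that powers of $L$ are $e^{o(tb)}$. Lemmas \ref{upper} and \ref{lower} and Proposition \ref{compare} give
\begin{equation}\label{terms}
|c_k|e^{st\lambda_k}\leq e^{sta+tb(\Psi_k+o(1))}\quad(k\leq n),\qquad\|u_{AL}(st)\|\geq e^{sta+tb(\Psi_{k_*}-o(1))}.
\end{equation}
In the expansion $u_{AL}(st)=\sum_kc_ke^{st\lambda_k}\varphi_k$, the sum over $k>n$ has norm at most $e^{st\lambda_{n+1}}\|u_0\|$.

Given $\ep>0$, Theorem \ref{spec}(i) and Lemma \ref{exit} allow us to choose $A$, then $n$, then $\tau>0$ so that the following hold, for large $t$, with probability at least $1-\ep$:
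\begin{itemize}
\item the bound of Lemma \ref{exit} holds;
\item $\Psi_{k_*}-\tau$ exceeds $-A/20$, $s(\lambda_{n+1}-a)/b$, and every other $\Psi_k$ with $k\leq n$.
\end{itemize}
We also arrange that, with probability at least $1-\ep$, the point of $\Pi$ that attains $\Psi(s)$ is one of its $n$ highest points in $\Lambda_A\times\R$.

On the event just described, (\ref{terms}) shows that the terms with $k\neq k_*$ are exponentially smaller than $\|u_{AL}(st)\|$. Hence, up to an event of vanishing probability,
\begin{equation}\label{dom}
|c_{k_*}|e^{st\lambda_{k_*}}=e^{sta+tb(\Psi_{k_*}+o(1))},\qquad
\Big\|\frac{u(st)}{c_{k_*}e^{st\lambda_{k_*}}}-\varphi_{k_*}\Big\|_1\leq e^{-\tau tb/2}.
\end{equation}
By Theorem \ref{spec}(ii), $\|\varphi_{k_*}-\psi_{x_{k_*}}\|_1=o(a^{-d/4})$, and $\|\psi_y\|_1$ is a constant times $a^{-d/4}$. As $u(st)\geq0$, we get $c_{k_*}>0$ and
\begin{equation}\label{final}
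\Big\|p(st)-\frac{\psi_{x_{k_*}}}{\|\psi_{x_{k_*}}\|_1}\Big\|_1\to0,\qquad\frac{\log U(st)-sta}{tb}-\Psi_{k_*}\to0 .
\end{equation}
In particular $X(st)=x_{k_*}+o(a^{-1/2})$.

This argument applies simultaneously to finitely many values of $s$. By Theorem \ref{spec}(i), the triples $(k_*(s),x_{k_*}/L,\Psi_{k_*})$ converge jointly in law to their analogues for the $n$ highest points of $\Pi$ in $\Lambda_A\times\R$. Letting $\ep\to0$ finishes the proof. \qed

\subsection{Proof of Theorem \ref{aging}}
Part (i) follows from (\ref{final}) with $s=1$, because $X(t)=x_{k_*}+o(a^{-1/2})$ and $a\sim\bar a_t$.

For part (ii) we use (\ref{final}) with $s=1$ and $s=1+\theta$. If $k_*(1)=k_*(1+\theta)$, the $L^1$ distance between the two densities tends to $0$. Otherwise their centers are at a distance of order $L$, and the $L^1$ distance tends to $2$. So the limit in (\ref{corr}) equals $\pro(Z(1)=Z(1+\theta))$.

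A point $(z,\eta)$ of $\Pi$ is the maximizer at both times exactly when $\Pi$ has no point $(y,\eta')$ with
\[
\eta'>\eta+\min\Big\{|y|-|z|,\frac{|y|-|z|}{1+\theta}\Big\}.
\]
This region has intensity $e^{-\eta}I(z)$, where $I(z)$ is the inner integral in (\ref{corr}). By the Mecke formula,
\[
\pro(Z(1)=Z(1+\theta))=\int_{\R^d}\int_\R e^{-\eta}\exp\big(-e^{-\eta}I(z)\big)d\eta\,dz=\int_{\R^d}\frac{dz}{I(z)} ,
\]
which is (\ref{corr}). \qed

\end{document}
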